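\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\EXPSPACE}{\mathrm{EXPSPACE}}

\begin{document}

\title{The B\'ezout inequality for $D$-modules: the sharp exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I$ be a left ideal of linear differential operators in $n$
variables over a field of characteristic $0$, generated by operators of
order at most $d$ and having finite rank. For constant coefficients the
rank is at most $d^n$ by B\'ezout's theorem. We prove that for polynomial
coefficients the largest possible rank lies between
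$\lfloor d/3^n\rfloor^{2^{n-1}}$ and $(2d)^{2^{n-1}}$. More generally,
the sharp exponent in Kolchin's problem for linear systems of codimension
$c$ is $2^{c-1}$. We also show that the Weyl algebra has no singly
exponential Nullstellensatz, and that deciding whether a left ideal in it
contains $1$ is $\EXPSPACE$-complete, even for holonomic ideals with
quadratic generators.

The lower bounds come from a construction which replaces the $N^2$-th
power of an operator by $N$-th powers, at the cost of one new variable
and without creating new solutions. The upper bound comes from Macaulay's
description of Hilbert polynomials.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The B\'ezout problem for differential equations}
Let $k$ be a field of characteristic $0$ and let
$A_n=k\langle x_1,\dots,x_n,\pa_1,\dots,\pa_n\rangle$ be the Weyl
algebra. Let $B_n$ be the ring of differential operators with
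coefficients in $k(x)=k(x_1,\dots,x_n)$. The {\it rank} of a left ideal
$I\subset A_n$ is $\dim_{k(x)}B_n/B_nI$. When $k=\CC$ this is the number
of linearly independent holomorphic solutions of the corresponding system
near a general point.

Suppose that $I$ is generated by operators of order at most $d$ and that
its rank is finite. How large can the rank be? For constant coefficients
the answer is $d^n$. The same bound holds for variable coefficients if
the principal symbols of the generators have no common non-trivial zero
over the algebraic closure of $k(x)$. In general, however, the rank may
be finite only because of integrability conditions, which appear after
the equations have been differentiated many times.

This is the linear case of a problem of Kolchin \cite{Ko}. To a system of
equations he attached a dimension polynomial. Its degree $n-c$ and its
normalized leading coefficient $\mu$ say, roughly, that the general
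solution depends on $\mu$ functions of $n-c$ variables; for $c=n$ the
number $\mu$ is the rank. Kolchin conjectured a bound for $\mu$ which is
a polynomial of degree $c$ in the orders of the equations.

\subsection{Known bounds}
The exact formula proposed by Kolchin needs a correction already for
$c=2$, but for linear systems with $c\le 2$ the growth rate $d^c$ is
right (cf. \cite{KLMP}). For arbitrary $c$, Grigoriev \cite{Gr} proved a
``weak B\'ezout inequality'', in which $d$ has the exponent
$2c\cdot4^{c-1}$. Kondratieva \cite{Kon} obtained the exponent $2^{c-1}$
for graded ideals. To our knowledge it has remained open whether the
exponent $c$, or any exponent polynomial in $c$, is enough.

The situation for Gr\"obner bases is similar. Doubly exponential degree
bounds were proved by Aschenbrenner and Leykin \cite{AL} and by Chistov
and Grigoriev \cite{CG}, and the commutative examples of Mayr and Meyer
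\cite{MM} show that such bounds are unavoidable for general ideals. These
examples say nothing about ideals of finite rank or about the unit ideal.
In those two cases the commutative bounds are singly exponential, by
B\'ezout's theorem and by the effective Nullstellensatz \cite{Kol}.

\subsection{The sharp exponent}
We show that the correct exponent is $2^{c-1}$
(Corollary~\ref{C:sharp}). Thus the B\'ezout growth rate fails as soon as
there are three variables. For example, consider the following system of
order $d$ in four unknown functions of $x_1,x_2,x_3$:
\begin{equation}\label{E:example}
\begin{gathered}
\pa_3w=\pa_3p=0,\qquad \pa_2(w-x_2p)=0,\qquad
\pa_3^d\alpha=\pa_3^d\beta=0,\\
(1-x_3\pa_2^d)\alpha=w,\qquad (1-x_3\pa_1^d)\beta=w-x_3^dp.
\end{gathered}
\end{equation}
It has exactly $d^4$ linearly independent solutions. In $n$ variables we
construct an ideal $I$, generated in order at most $3^nd$, for which
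$A_n/I$ is a direct sum of $d^{2^{n-1}}$ copies of $k[x]$. So the large
rank occurs for holonomic systems all of whose solutions are polynomials.

Adding one equation to such a system, we get a system with no non-zero
solutions for which this fact cannot be derived with fewer than
$d^{2^{n-1}}-1$ differentiations. Both phenomena remain doubly
exponential for operators of total degree $2$. Finally, we prove that it
is $\EXPSPACE$-complete to decide whether a left ideal of the Weyl algebra
over $\QQ$ contains $1$, and that the rank of a holonomic ideal cannot be
computed in polynomial space. For polynomial rings the first of these
problems can be solved in polynomial space, by \cite{Kol}.

\subsection{Square roots of exponents}
All the lower bounds rest on one observation. Let $x$ be a new variable,
let $b$ be an operator in the old variables, and let $u,v$ be independent
of $x$. Then the equations
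$$
\pa_x^Nw=0,\qquad (1-xb)w=u-x^Nv
$$
have a solution $w$ if and only if $v=b^Nu$, and $w$ is then unique. For
$b=a^N$ this expresses $a^{N^2}$ through the $N$-th powers of $a$, $x$
and $\pa_x$. The plan of squaring an exponent repeatedly, and then
simulating a counter machine, is that of \cite{MM}. The new point is that
by using $x$ and $\pa_x$ together one can carry it out without any
extraneous solutions. B\'ezout's theorem forbids this in the commutative
case.

The paper is organized as follows. Section~\ref{S:models} sets up the
language and proves the statement just described. In
Section~\ref{S:lower} we construct the ideals of large rank. In
Section~\ref{S:upper} we prove the upper bound, and we note that in a
fixed positive characteristic the exponent for the rank is $n$.
Section~\ref{S:complexity} deals with quadratic operators and with
complexity.

\section{Systems of equations and their models}\label{S:models}

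Unless stated otherwise $k$ has characteristic $0$. All modules are left
modules. The {\it order} of an element of $A_n$ is its degree in the
$\pa_i$, and its {\it degree} is its total degree in the $x_i$ and the
$\pa_i$.

\subsection{Systems}
A {\it system} $\Sigma$ over $A_n$ is a finite set of equations
$\sum_ja_{ij}u_j=0$ in unknowns $u_1,\dots,u_\ell$, with $a_{ij}\in A_n$.
Let $M(\Sigma)$ be the quotient of $A_n^\ell$ by the submodule generated
by the rows of $(a_{ij})$. For an $A_n$-module $F$ let
$\Sol(\Sigma,F)\subset F^\ell$ be the space of solutions in $F$. The
functor $F\mapsto\Sol(\Sigma,F)$ is represented by $M(\Sigma)$. A system
with one unknown is a list of generators of a left ideal $I$, and then
$M(\Sigma)=A_n/I$.

The next lemma is the standard elementary case of Kashiwara's
equivalence, written after a Fourier transform. We recall the proof.

\begin{Lem}\label{L:kash}
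Let $F$ be an $A_n$-module and let $y=(y_1,\dots,y_m)$ be some of the
variables. Let $F_0\subset F$ be the common kernel of the $\pa_{y_i}$.
Then the multiplication map $k[y]\otimes F_0\to F$ is injective. For
$N\ge1$ it identifies the polynomials of degree less than $N$ in each
$y_i$ with the common kernel of the $\pa_{y_i}^N$.
\end{Lem}

\begin{proof}
Let $m=1$. If $w=\sum_{j\le s}y^jc_j$ with $c_j\in F_0$, then
$\pa_y^sw=s!\,c_s$ and $\pa_y^{s+1}w=0$. This gives the injectivity and
one inclusion. Conversely, let $\pa_y^Nw=0$. Then
$c=\pa_y^{N-1}w/(N-1)!$ lies in $F_0$ and $\pa_y^{N-1}(w-y^{N-1}c)=0$, so
we conclude by induction on $N$. The general case follows by treating the
variables one at a time.
\end{proof}

In particular, $\ker\pa^e\simeq F_0^{\,e}$ functorially in an
$A_1$-module $F$. Hence
\begin{equation}\label{E:ode}
A_1/A_1\pa_1^e\simeq k[x_1]^{\oplus e}.
\end{equation}

\subsection{Models}
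Let $\Sigma$ be a system over $A_n$ and let $\Sigma'$ be a system over
$A_{n+m}$, where $m\ge0$. Denote the new variables by $y_1,\dots,y_m$.
For an $A_{n+m}$-module $F$, the common kernel $F_0$ of the $\pa_{y_i}$
is an $A_n$-module. We say that $\Sigma'$ is a {\it model} of $\Sigma$ if
there is a matrix $G$, whose entries are operators in the new variables
only, such that multiplication by $G$ is a bijection
$$
\Sol(\Sigma',F)\longrightarrow\Sol(\Sigma,F_0)
$$
for every $F$. In most cases the unknowns of $\Sigma'$ will include those
of $\Sigma$, and $G$ will forget the others.

A model of a model of $\Sigma$ is a model of $\Sigma$. The functor
$F\mapsto\Sol(\Sigma,F_0)$ is represented by $M(\Sigma)\otimes k[y]$. So
by Yoneda's lemma a model gives an isomorphism
\begin{equation}\label{E:model}
M(\Sigma)\otimes k[y]\simeq M(\Sigma').
\end{equation}
It sends $u_j\otimes1$ to the class of the $j$-th row of $G$.

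\subsection{Power equations}\label{SS:power}
We call an equation {\it elementary} if all its coefficients have degree
at most $1$. A {\it power equation} with {\it base} $a\in A_n$ and
{\it exponent} $e$ is an equation $v=a^eu$, where each of $u,v$ is either
an unknown or $0$.

Let $\Sigma$ consist of some elementary equations and of $m$ power
equations
$$
v_i=a_i^{N^2}u_i\qquad(i=1,\dots,m).
$$
We define a system $\sqrt\Sigma$ with one new variable $x$ and with $3m$
new unknowns $w_i,p_i,q_i$. It consists of the following equations:

1) the elementary equations of $\Sigma$;

2) the equation $\pa_xu=0$ for every unknown $u$ of $\Sigma$;

3) the elementary equations $w_i-xp_i=u_i-q_i$;

4) the $3m$ power equations
$$
0=\pa_x^Nw_i,\qquad p_i=a_i^Nw_i,\qquad q_i=x^Nv_i.
$$

\begin{Prop}\label{P:root}
The system $\sqrt\Sigma$ is a model of $\Sigma$. Every component of every
solution of $\sqrt\Sigma$ is annihilated by $\pa_x^{N+1}$.
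\end{Prop}

\begin{proof}
The equations 1) and 2) say that the old unknowns lie in $F_0$ and
satisfy the elementary equations of $\Sigma$. Fix such values. The
remaining equations are independent for different $i$, so we drop the
index.

Put $b=a^N$. This operator commutes with $x$ and preserves $F_0$. By
Lemma~\ref{L:kash}, the equation $\pa_x^Nw=0$ means that
$w=\sum_{j<N}x^jc_j$ with uniquely determined $c_j\in F_0$. The other two
equations in 4) determine $p$ and $q$, and 3) becomes
$$
c_0+\sum_{j=1}^{N-1}x^j(c_j-bc_{j-1})-x^Nbc_{N-1}=u-x^Nv.
$$
By the injectivity in Lemma~\ref{L:kash} we may compare coefficients. We
find that the equation holds if and only if $c_j=b^ju$ for all $j<N$ and
$v=b^Nu$. Thus $w,p,q$ exist if and only if $v=a^{N^2}u$, and they are
then unique. They are polynomials in $x$ of degree at most $N$ with
coefficients in $F_0$, which gives the second assertion.
\end{proof}

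\section{Holonomic ideals of large rank}\label{S:lower}

\subsection{The main result}
Here is the lower bound, together with its consequence for the
Nullstellensatz.

\begin{Thm}\label{T:lower}
Let $n,d\ge1$ and put $e=d^{2^{n-1}}$. There exist operators
$f_0,f_1,\dots,f_s\in A_n$ of order at most $3^nd$ with the following
properties.
\begin{enumerate}
\item Let $I=A_nf_1+\dots+A_nf_s$. Then $A_n/I\simeq k[x]^{\oplus e}$.
In particular, $A_n/I$ is holonomic, and both its rank and its length are
equal to $e$.
\item The operators $f_0,\dots,f_s$ generate the unit left ideal of
$A_n$. In every identity
$$
1=a_0f_0+a_1f_1+\dots+a_sf_s
$$
with $a_i\in B_n$, the order of $a_0$ is at least $e-1$.
\end{enumerate}
\end{Thm}

We shall construct a model with one unknown of the ordinary differential
equation $\pa_1^eu=0$. Let us first show that this is enough.

\begin{Lem}\label{L:conseq}
Let the system $f_1\Phi=\dots=f_s\Phi=0$ over $A_n$ be a model of the
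equation $\pa_1^eu=0$ over $A_1$, with the bijection given by $u=g\Phi$.
Put $f_0=(\pa_1-1)g$. Then the assertions (1) and (2) of
Theorem~\ref{T:lower} hold for this value of $e$.
\end{Lem}

\begin{proof}
By \eqref{E:model} we have
$$
A_n/I\simeq A_n/(A_n\pa_1^e+A_n\pa_2+\dots+A_n\pa_n),
$$
and the class $u$ of $g$ on the left corresponds to the class of $1$ on
the right. Together with \eqref{E:ode} this proves (1).

The element $u$ generates $A_n/I$, and
$$
u=-(1+\pa_1+\dots+\pa_1^{e-1})(\pa_1-1)u.
$$
Hence the class of $f_0$ generates $A_n/I$, that is, $I+A_nf_0=A_n$.

Now take an identity as in (2) and multiply it on the left by $g$. In
$B_n/B_nI$ we get $u=ga_0(\pa_1-1)u$. Write $ga_0$ with its coefficients
on the left, and let $b(\pa_1)$ be the sum of the terms which do not
contain $\pa_2,\dots,\pa_n$; here $b\in k(x)[T]$. The other terms
annihilate $(\pa_1-1)u$. The elements $u,\pa_1u,\dots,\pa_1^{e-1}u$ form
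a basis of $B_n/B_nI$ over $k(x)$, so
$$
b(T)(T-1)\equiv1\pmod{T^e}.
$$
Therefore $\deg b\ge e-1$. Since $g$ does not involve $\pa_1$, the degree
of $a_0$ in $\pa_1$ is at least $e-1$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:lower}}
For $n=1$ we take $f_1=\pa_1^d$ and $g=1$. Let $n\ge2$. Let $\Sigma_1$
consist of the single power equation $0=\pa_1^eu$, and put
$\Sigma_{j+1}=\sqrt{\Sigma_j}$ for $j<n$, the new variable being
$x_{j+1}$. By induction, $\Sigma_j$ has $(3^j-1)/2$ unknowns and
$3^{j-1}$ power equations. Their exponent is $d^{2^{n-j}}$, and each of
their bases is one of the $x_i$ or $\pa_i$.

Thus $\Sigma_n$ is a system $\sum_ja_{ij}u_j=0$ of order at most $d$ in
$\ell=(3^n-1)/2$ unknowns. We number the unknowns so that $u_1=u$. By
Proposition~\ref{P:root}, $\Sigma_n$ is a model of $\Sigma_1$, and all its
solutions are annihilated by $\pa_n^{d+1}$.

It remains to pass to one unknown without adding variables. Put
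$L=\ell(d+1)$. A polynomial $\Phi\in k[x_n]$ of degree less than $L$ can
be written uniquely as
$$
\Phi=\sum_{j=1}^{\ell}x_n^{(j-1)(d+1)}\phi_j,\qquad\deg\phi_j\le d.
$$
Every linear map from the space of such $\Phi$ to $k[x_n]$ is induced by
an operator $\sum_{i<L}\gamma_i(x_n)\pa_n^i$: one finds the $\gamma_i$
successively from the values of the map on $1,x_n,\dots,x_n^{L-1}$. Let
$g_j$ be the operator of this form which induces $\Phi\mapsto\phi_j$. By
Lemma~\ref{L:kash}, for every $A_n$-module $F$ the map
$\Phi\mapsto(g_1\Phi,\dots,g_\ell\Phi)$ is a bijection
$$
\ker(\pa_n^L|_F)\longrightarrow\ker(\pa_n^{d+1}|_F)^{\ell}.
$$
The target contains $\Sol(\Sigma_n,F)$. Hence this map identifies
$\Sol(\Sigma_n,F)$ with the space of solutions of
\begin{equation}\label{E:scalar}
\pa_n^L\Phi=0,\qquad\Big(\sum_ja_{ij}g_j\Big)\Phi=0\quad\text{for all }i.
\end{equation}
So \eqref{E:scalar} is a model of $\Sigma_1$, with $g=g_1$. The operators
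in \eqref{E:scalar}, as well as $(\pa_1-1)g_1$, have order at most
$$
d+L-1\le d+2\ell d=3^nd.
$$
The theorem now follows from Lemma~\ref{L:conseq}. \qed

\medskip
\noindent
{\bf Remark.} The system \eqref{E:example} is a shortened form of
$\Sigma_3$. By the computation in Proposition~\ref{P:root}, the equations
involving $\alpha$ and $\beta$ say that $\pa_2^{d^2}w=0$ and
$p=\pa_1^{d^2}w$. The same computation then shows that $u=w-x_2p$
determines the solution and is an arbitrary polynomial in $x_1$ of degree
less than $d^4$.

\section{The upper bound}\label{S:upper}

The method of this section, which compares the Hilbert polynomials of a
submodule and of the quotient by it, goes back to Dub\'e \cite{Du}. It
was applied to differential operators in \cite{AL} and, for graded
ideals, in \cite{Kon}. For arbitrary systems we must also account for the
components which homogenization creates at infinity.

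\subsection{The dimension polynomial}\label{SS:dim}
Let $K$ be any field with $n$ commuting derivations, and let
$B=K\langle\pa_1,\dots,\pa_n\rangle$ be the corresponding ring of
operators. Let $B_{\le z}$ be the space of operators of order at most $z$.
For a submodule $R\subset B^\ell$ put $M=B^\ell/R$, and let $M_z$ be the
image of $B_{\le z}^\ell$ in $M$. All dimensions are taken over $K$.

Let $\epsilon_1,\dots,\epsilon_\ell$ be the standard basis of $B^\ell$.
We order the monomials $\pa^\alpha\epsilon_j$ first by $|\alpha|$, then
lexicographically by $\alpha$, and then by $j$. The leading monomial of
$\pa_if$ is $\pa_i$ times that of $f$. Put $S=K[\xi_1,\dots,\xi_n,h]$. Let
$I_j\subset S$ be the ideal generated by those $\xi^\alpha$ for which
$\pa^\alpha\epsilon_j$ is the leading monomial of an element of $R$. Then
\begin{equation}\label{E:hilb}
\dim M_z=\sum_{j=1}^\ell\dim(S/I_j)_z.
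\end{equation}
So for large $z$ this is a polynomial $\omega(z)$. If $M\neq0$ we write
$$
\omega(z)=\mu\,\frac{z^{n-c}}{(n-c)!}+\text{lower terms},\qquad\mu>0.
$$
We call $c$ the {\it codimension} of $M$; the number $\mu$ is Kolchin's
{\it typical dimension}. For $c=n$ we have $\mu=\dim M$. For $c=0$ we have
$\mu\le\ell$.

\subsection{Hilbert polynomials}
Let $\mathcal H$ be the set of Hilbert polynomials of closed subschemes
of projective spaces over $K$, including the zero polynomial. It is closed
under addition, since two schemes can be placed in disjoint linear
subspaces of a larger projective space. It is also closed under
$P(z)\mapsto P(z+d)$ for $d\ge0$. Indeed, the part of degree at least $d$
of a homogeneous coordinate ring is generated in degree $d$, so it has a
finite filtration whose quotients are cyclic modules generated in degree
$d$.

We shall use the following theorem of Macaulay, in the form given by
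Gotzmann (\cite{Go}; cf. \cite{BH}, Sections 4.2 and 4.3). Every
$P\in\mathcal H$ can be written as
\begin{equation}\label{E:gotz}
P(z)=\sum_{i=0}^{r-1}\binom{z+a_i-i}{a_i},\qquad
a_0\ge a_1\ge\dots\ge a_{r-1}\ge0,
\end{equation}
for some $r\ge0$.

\begin{Thm}\label{T:upper}
Let $R\subset B^\ell$ be generated by elements of order at most $d$,
where $d\ge1$. If $M=B^\ell/R$ is non-zero and has codimension $c\ge1$,
then its typical dimension satisfies
$$
\mu\le(2\ell d)^{2^{c-1}}.
$$
\end{Thm}

The theorem is a numerical consequence of the following lemma.

\begin{Lem}\label{L:identity}
Under these assumptions there is $P\in\mathcal H$ of degree less than $n$
such that
\begin{equation}\label{E:identity}
\ell\binom{z+d+n}{n}-\ell\binom{z+n}{n}
=P(z)+\mu\,\frac{z^{n-c}}{(n-c)!}+E(z),
\end{equation}
where $E$ is a polynomial of degree less than $n-c$ (so $E=0$ if $c=n$).
\end{Lem}

\begin{proof}
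Let $f_1,\dots,f_s\in B_{\le d}^\ell$ generate $R$, and put
$R_z=\sum_iB_{\le z-d}f_i\subset B_{\le z}^\ell$. Let $J_j\subset S$ be
spanned in degree $z$ by those $\xi^\alpha h^{z-|\alpha|}$ for which
$\pa^\alpha\epsilon_j$ is the leading monomial of an element of $R_z$.
This is an ideal, because $R_z$ and $\pa_iR_z$ are contained in
$R_{z+1}$. We have
$$
\ell\binom{z+n}{n}-\dim R_z=\sum_j\dim(S/J_j)_z.
$$
Since $R$ is the union of the $R_z$, we have $I_j=(J_j:h^m)$ for all $j$
if $m$ is large. For such $m$ one has $J_j=I_j\cap(J_j+h^mS)$, and so
there are exact sequences
$$
0\to S/J_j\to S/I_j\oplus S/(J_j+h^mS)\to S/(I_j+h^mS)\to0.
$$
The element $h$ is not a zero divisor on $S/I_j$. Hence the Hilbert
polynomials of the last terms add up to $\omega(z)-\omega(z-m)$. Let
$H\in\mathcal H$ be the sum of the Hilbert polynomials of the rings
$S/(J_j+h^mS)$; its degree is less than $n$. Replacing $z$ by $z+d$, we
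obtain for large $z$
\begin{equation}\label{E:three}
\ell\binom{z+d+n}{n}=\dim R_{z+d}+H(z+d)+\omega(z+d-m).
\end{equation}

The space $R_{z+d}$ is the image of $B_{\le z}^s$ under the surjection
$B^s\to R$ given by the $f_i$. Applying \eqref{E:hilb} to this
presentation of $R$, we see that $\dim R_{z+d}$ is the sum of the Hilbert
functions of $s$ quotients of $S$. Since $c\ge1$, comparison of the
coefficients of $z^n$ in \eqref{E:three} shows that exactly $\ell$ of
these quotients are equal to $S$. So for large $z$
$$
\dim R_{z+d}=\ell\binom{z+n}{n}+H'(z),
$$
where $H'\in\mathcal H$ has degree less than $n$. We take
$P(z)=H'(z)+H(z+d)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:upper}}
Write $P$ as in \eqref{E:gotz} and put $c_i=n-a_i$. Then
$1\le c_0\le c_1\le\cdots$. Let $b_j$ be the number of $i$ with
$c_i\le j$. Thus $b_0=0$, and $c_i=j$ exactly when $b_{j-1}\le i<b_j$.

For $a\ge0$ and any integer $i$, the series
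$\sum_{z\ge0}\binom{z+a-i}{a}t^z$ differs from $t^i(1-t)^{-a-1}$ by a
Laurent polynomial in $t$. Let us pass to generating series in
\eqref{E:identity}, put $\tau=1-t$ and multiply by $\tau^{n+1}$. We get
the following congruence in $\QQ[[\tau]]$:
$$
\ell\big((1-\tau)^{-d}-1\big)\equiv
\sum_i(1-\tau)^i\tau^{c_i}+\mu\tau^c\pmod{\tau^{c+1}}.
$$
Put $\beta_j=b_j$ for $j<c$ and $\beta_c=b_c+\mu$. Comparing the
coefficients of $\tau^j$ for $1\le j\le c$, we find
$$
\beta_j=b_{j-1}+\ell\binom{d+j-1}{j}
+\sum_{q=1}^{j-1}(-1)^{q-1}\sum_{i:\,c_i=j-q}\binom iq.
$$
We omit the terms with even $q$ and use
$\sum_{i<b}\binom iq=\binom b{q+1}$. This gives
\begin{equation}\label{E:rec}
\beta_j\le b_{j-1}+\ell d^j
+\sum_{q<j,\ q\text{ odd}}\binom{b_{j-q}}{q+1}.
\end{equation}

Put $X_j=(2\ell d)^{2^{j-1}}$. We claim that $\beta_j\le X_j$ for
$1\le j\le c$. For $j=1$ we have $\beta_1=\ell d$. Let $j\ge2$ and assume
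the claim for smaller indices. Since $X_{j-1}\ge2$, we have
$$
b_{j-1}+\binom{b_{j-1}}2\le\frac{X_{j-1}(X_{j-1}+1)}2\le\frac34X_j.
$$
Since $j\le2^{j-1}$, we have $\ell d^j\le2^{-j}X_j$. This settles the cases
$j=2,3$, in which \eqref{E:rec} has no other terms. For $3\le q<j$ the
inequality $q+1\le2^q$ gives
$$
\binom{b_{j-q}}{q+1}\le\frac{X_{j-q}^{\,q+1}}{(q+1)!}\le\frac{X_j}{(q+1)!}.
$$
The sum of these terms over odd $q\ge3$ is less than $X_j/16$. So for
$j\ge4$ we get $\beta_j\le(\frac34+\frac1{16}+\frac1{16})X_j\le X_j$. The
claim follows, and $\mu\le\beta_c\le X_c$. \qed

\begin{Cor}\label{C:sharp}
Let $1\le c\le n$ and $d\ge1$. Let $\mu(n,c,d)$ be the largest typical
dimension of a module $B_n/B_nI$ of codimension $c$, where $I\subset A_n$
is generated by operators of order at most $d$. Then
$$
\lfloor d/3^c\rfloor^{2^{c-1}}\le\mu(n,c,d)\le(2d)^{2^{c-1}}.
$$
\end{Cor}

\begin{proof}
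The second inequality is Theorem~\ref{T:upper}. For the first we may
assume that $d\ge3^c$. Theorem~\ref{T:lower} gives an ideal of $A_c$,
generated in order at most $d$, of rank
$e=\lfloor d/3^c\rfloor^{2^{c-1}}$. Let $I$ be the ideal which it
generates in $A_n$. As a filtered vector space over $k(x)$, the module
$B_n/B_nI$ is the tensor product of an $e$-dimensional space with the
space of polynomials in $\pa_{c+1},\dots,\pa_n$. So it has codimension $c$
and typical dimension $e$.
\end{proof}

Thus for fixed $c$ the growth in $d$ is determined up to a constant
factor. We have not tried to find the best constant.

\subsection{The case of characteristic $p$}
The assumption on $k$ cannot be dropped from Theorem~\ref{T:lower}. Let
$k$ have characteristic $p>0$ and let $K=k(x)$; the ring $B$ consists of
operators without divided powers. The elements $\eta_i=\pa_i^p$ are
central (cf. \cite{BMR}), and $B^\ell$ is a free module of rank
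$\rho=\ell p^n$ over the commutative ring $K[\eta_1,\dots,\eta_n]$.

Let $R\subset B^\ell$ be generated by elements $f_i$ of order at most
$d$, and assume that $M=B^\ell/R$ is finite-dimensional. Over $K[\eta]$
the module $R$ is generated by the $\pa^\alpha f_i$ with all
$\alpha_j<p$. Their coordinates have degree at most $\delta=d/p+n$ in
$\eta$. The zeroth Fitting ideal of $M$ annihilates $M$, has finite
colength, and is generated in degree at most $\rho\delta$. By B\'ezout's
inequality its colength is at most $(\rho\delta)^n$. Hence
$$
\dim_KM\le(\ell p^n)^{n+1}(d/p+n)^n.
$$
So for fixed $p$, $n$ and $\ell$ the rank is $O(d^n)$.

\section{Quadratic operators and complexity}\label{S:complexity}

We return to characteristic $0$. The system $\Sigma_n$ of
Section~\ref{S:lower} has exponentially many unknowns. We now spend a few
more variables at each step in order to keep the whole system of
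polynomial size.

\subsection{Merging power equations}\label{SS:merge}
Let $\Sigma$ consist of elementary equations and of power equations
$v_i=a_i^eu_i$, $i=1,\dots,m$, with a common exponent. Introduce new
variables $z_1,\dots,z_m$ and new unknowns $U,V$. We keep the elementary
equations, we require every old unknown to be annihilated by all the
$\pa_{z_i}$, and we replace the power equations by
$$
U=\sum_iz_iu_i,\qquad V=\sum_iz_iv_i,\qquad V=a^eU,\qquad
\text{where }a=\sum_iz_i\pa_{z_i}a_i.
$$
If $\phi$ is annihilated by all the $\pa_{z_i}$, then
$a(z_i\phi)=z_ia_i\phi$. So the last equation reads
$\sum_iz_i(v_i-a_i^eu_i)=0$, and by Lemma~\ref{L:kash} it is equivalent to
the original power equations. We have obtained a model of $\Sigma$ with a
single power equation.

\begin{Prop}\label{P:quadratic}
Let $\Sigma$ be a system over $A_n$ with $\ell$ unknowns. Assume that it
consists of elementary equations and of $m\ge1$ power equations of
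exponent $2^{2^r}$, whose bases are among the $x_i$ and $\pa_i$. Then
$\Sigma$ has a model with one unknown and $O(n+\ell+m+r)$ variables, all
of whose operators have degree at most $2$. For $k=\QQ$ it can be
constructed in time polynomial in $n,\ell,m,r$ and the size of the
elementary equations.
\end{Prop}

\begin{proof}
By a {\it formula} we mean an expression built from the variables and the
derivatives by sums and products. Its {\it length} is the number of
occurrences of these symbols.

First we merge the power equations as in \ref{SS:merge}. The base of the
resulting power equation is given by a formula of length $3m$. Then we
repeat the following step $r$ times: apply Proposition~\ref{P:root}, and
merge the three power equations which it produces. Each step adds four
variables and five unknowns, and replaces the exponent by its square
root. It replaces the base $a$ by
$$
z_1\pa_{z_1}\pa_x+z_2\pa_{z_2}a+z_3\pa_{z_3}x,
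$$
so the length of the formula grows by $8$. In the end we have elementary
equations and one equation $V=a^2U$, where $a^2$ is given by a formula of
length $6m+16r$.

Next we break up this equation. An equation $v=(b+b')u$ is replaced by
$v=w+w'$, $w=bu$, $w'=b'u$, and an equation $v=bb'u$ is replaced by
$v=bw$, $w=b'u$, where $w,w'$ are new unknowns. These replacements do not
change the solutions. After $O(m+r)$ of them we obtain a model
$\sum_ja_{ij}u_j=0$ of $\Sigma$ in which all equations are elementary. It
has $\ell'=O(\ell+m+r)$ unknowns.

Finally, introduce new variables $y_1,\dots,y_{\ell'}$ and consider the
equations
$$
\pa_{y_i}\pa_{y_j}\Phi=0,\qquad
\Big(\sum_jy_j\pa_{y_j}-1\Big)\Phi=0,\qquad
\Big(\sum_ja_{ij}\pa_{y_j}\Big)\Phi=0.
$$
They have degree at most $2$. They form a model of the previous system,
with mutually inverse maps $u_j=\pa_{y_j}\Phi$ and $\Phi=\sum_jy_ju_j$.
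Every step writes down polynomially many explicit equations, which gives
the assertion about time.
\end{proof}

Let us apply this to the equation $\pa_1^eu=0$ with $e=2^{2^r}$. The
operator $g$ of Lemma~\ref{L:conseq} is then one of the $\pa_{y_j}$, so
$f_0$ also has degree $2$. We obtain the following result.

\begin{Cor}\label{C:quadratic}
For every $r\ge1$ there exist $n=O(r)$ and operators
$f_0,\dots,f_s\in A_n$ of degree at most $2$ which satisfy the assertions
(1) and (2) of Theorem~\ref{T:lower} with $e=2^{2^r}$.
\end{Cor}

\noindent
{\bf Remark.} It follows that Gr\"obner bases of holonomic systems can
have doubly exponential order. Indeed, the initial ideal of $B_nI$ for any
monomial order has colength $e$. Its minimal generators therefore include
powers $\xi_1^{m_1},\dots,\xi_n^{m_n}$ with $m_1\cdots m_n\ge e$. So every
Gr\"obner basis contains an operator of order at least $e^{1/n}$.

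\subsection{The consistency problem}
Let $k=\QQ$. By the {\it consistency problem} we mean the problem of
deciding whether given operators $f_1,\dots,f_s\in A_n$ generate a proper
left ideal $I$. The number $n$ is part of the input. The operators are
given as sums of monomials, with coefficients in binary and exponents in
unary. Reductions are polynomial time many-one reductions.

\begin{Thm}\label{T:complexity}
The consistency problem is $\EXPSPACE$-complete. It is $\EXPSPACE$-hard
even on the inputs for which all $f_i$ have degree at most $2$ and $A_n/I$
is either $0$ or isomorphic to $\QQ[x]$.
\end{Thm}

For such inputs the rank is $0$ or $1$, and the system is consistent if
and only if it has a non-zero polynomial, holomorphic or formal solution.
By the space hierarchy theorem, none of these properties can be decided in
polynomial space.

\subsection{Counter machines}
A {\it counter machine} has three counters with values in the non-negative
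integers, and a finite set of states containing an initial state $q_0$ and
a halting state. Every state other than the halting one carries an
instruction of one of two kinds:

1) add $1$ to the counter $i$ and go to the state $q'$;

2) if the counter $i$ is zero, go to $q'$; otherwise subtract $1$ from it
and go to $q''$.

\noindent
The machine starts at time $0$ in the state $q_0$, with all counters zero.

Given a machine and a number $r$ in unary, it is $\EXPSPACE$-hard to
decide whether the machine halts in fewer than $2^{2^r}$ steps. This is a
standard consequence of the simulation in \cite{FMR} (cf. \cite{MM}); let
us recall the reason. A Turing machine which decides a language in space
$2^{\mathrm{poly}}$ makes at most $2^{2^{\mathrm{poly}}}$ steps. Two
counters store the parts of its tape on either side of the head, as
integers at most $2^{2^{\mathrm{poly}}}$. The third is used to multiply
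and divide them by the size of the alphabet, so one step is simulated in
time $2^{2^{\mathrm{poly}}}$. The input word is loaded by polynomially many
instructions, and rejection is replaced by an infinite loop.

\subsection{Proof of Theorem~\ref{T:complexity}: the lower bound}
Fix a counter machine and put $N=2^{2^r}$. We define a system $\Sigma$ in
the variables $t,x_1,x_2,x_3$. It has an unknown $u$, two unknowns
$w_q,v_q$ for every state $q$, and two more unknowns $w_q^0,w_q^+$ for
every state with an instruction of the second kind. The equations are as
follows.

a) The unknown $u$ is annihilated by the four derivatives.

b) If $q$ has an instruction of the second kind for the counter $i$, then
$$
w_q=w_q^0+x_iw_q^+,\qquad\pa_iw_q^0=0.
$$

c) Each $v_q$ is equal to the sum of the contributions made to it by all
the instructions. An instruction of the first kind at a state $q$
contributes $x_iw_q$ to $v_{q'}$. An instruction of the second kind at $q$
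contributes $w_q^0$ to $v_{q'}$ and $w_q^+$ to $v_{q''}$.

d) We have $w_{q_0}=u+tv_{q_0}$, and $w_q=tv_q$ for $q\neq q_0$.

e) All the $w_q$, $w_q^0$, $w_q^+$ are annihilated by the $N$-th powers of
the four derivatives.

\noindent
The equations a)--d) are elementary, and e) consists of power equations.

Let $W$ be the space of solutions of $\Sigma$ in the module
$\mathcal O=\QQ[t,x_1,x_2,x_3]$. For a solution of a)--d) in $\mathcal O$
the unknown $u$ is a constant, and b) determines $w_q^0$ and $w_q^+$ from
$w_q$. By induction on $j$, the coefficient of $t^j$ in $w_q$ is equal to
$ux_1^{n_1}x_2^{n_2}x_3^{n_3}$ if at time $j$ the machine is in the state
$q$ with counters $n_1,n_2,n_3$. In all other cases, including the case
when the machine has halted before time $j$, this coefficient is zero.

If the machine halts in fewer than $N$ steps, then its counters stay below
$N$, and these formulas define a solution of a)--e) for every constant
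$u$. Otherwise some $w_q$ contains a term with $t^N$, and e) forces $u=0$.
Thus $\dim W=1$ in the first case and $W=0$ in the second.

Now let $F$ be any $A_4$-module, and let $F_0$ be the common kernel of the
four derivatives. By a), c), e) and Lemma~\ref{L:kash}, every solution in
$F$ takes values in the submodule $\mathcal O\otimes F_0$. Hence
$\Sol(\Sigma,F)=W\otimes F_0$. It follows that $M(\Sigma)\simeq\mathcal O$
in the first case and $M(\Sigma)=0$ in the second.

Proposition~\ref{P:quadratic} now produces, in polynomial time, operators
of degree at most $2$ generating an ideal $I\subset A_n$. By
\eqref{E:model} we have $A_n/I\simeq\QQ[x]$ if the machine halts in fewer
than $N$ steps, and $I=A_n$ otherwise. This is the required reduction.

\subsection{Proof of Theorem~\ref{T:complexity}: the upper bound}
This part follows from known results, by the argument which Mayr \cite{Ma}
used for polynomial rings. Let $d\ge2$ bound the degrees of the $f_i$. Let
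$\widetilde A_n$ be the homogenized Weyl algebra, with a central generator
$h$ and with relations $[\pa_i,x_j]=\delta_{ij}h^2$. Order its monomials
by degree and then lexicographically, with $h$ the smallest generator. It
is a quadric algebra of solvable type on $2n+1$ generators in the sense of
\cite{AL}. By the main theorem of \cite{AL}, a left ideal of such an
algebra generated in degree at most $d$ has a Gr\"obner basis consisting
of elements of degree at most
$$
D=2(d^2/2+d)^{2^{2n}}.
$$

Let $\widetilde I$ be the left ideal generated by the homogenizations of
the $f_i$. If $1\in I$, then $\widetilde I$ contains a power of $h$. Hence
it contains a homogeneous element with leading monomial $h^j$, where
$j\le D$. Since $h^j$ is the smallest monomial of its degree, we get
$h^j\in\widetilde I$. Thus $1\in I$ if and only if $1$ is a $\QQ$-linear
combination of the products $x^\alpha\pa^\beta f_i$ of degree at most $D$.

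This is a question about a system of linear equations over $\QQ$ of doubly
exponential size. Each entry of its matrix has exponential bit length and
can be computed from its indices in exponential space. The rank of a
rational matrix can be computed in polylogarithmic parallel time
\cite{Mu}, and hence in space polylogarithmic in its size. Recomputing the
entries whenever they are needed, we decide the question in exponential
space. \qed

\end{document}
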